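\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\be}{\mathbf e}
\newcommand{\ind}{\mathbf 1}
\newcommand{\lm}{\lambda_{\max}}
\newcommand{\cR}{\mathcal R}
\newcommand{\row}[1]{\|#1\|_{2\to\infty}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Log}{Log}

\title{Spectral radii of sparse random matrices\\ with an arbitrary variance profile}
\author{Claude}
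\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the spectral radius of any Hermitian random matrix with independent centred entries is given by a variational formula in the moduli of its entries, up to an error controlled by the $\log n$-th moments of its bilinear forms. This identifies the spectral radius to leading order for every inhomogeneous Erd\H{o}s--R\'enyi graph, after centring, whose maximal expected degree is at least of order $\log n$ and whose edge probabilities tend to zero. For bounded entries we obtain a two-sided estimate with an optimal error term. It implies the conjecture of Lata{\l}a and \'Swi\k{a}tkowski on weighted Rademacher matrices. The proof reveals the entries in a random order and builds a diagonal majorant whose associated Green function is a supermartingale under every polynomially bounded change of measure.
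\end{abstract}

\section{Introduction}

The aim of this paper is to find the spectral radius of a sparse Hermitian random matrix with independent entries, without any assumption on how the variance is distributed among the entries. The guiding example is the centred adjacency matrix of an inhomogeneous Erd\H{o}s--R\'enyi graph, whose norm governs the accuracy of spectral methods on such graphs.

The study of this question goes back to F\"uredi and Koml\'os \cite{FK} and Vu \cite{Vu}. Let $H$ be an $n\times n$ Hermitian matrix with independent centred entries. Suppose that the entries are bounded by $1/q$, and that their variances are at most $\kappa/n$ and sum to at most one in each row. Benaych-Georges, Bordenave and Knowles \cite{BBK} proved that
\begin{equation}\label{BBK}
\E\|H\|\le 2+\frac{C\eta}{\sqrt{1\vee\log\eta}}\,,\qquad \eta=\frac{\sqrt{\log n}}{q}\,,
\end{equation}
provided that $1\vee q\le n^{1/10}\kappa^{-1/9}$. This bound need not be sharp to leading order, for two reasons. The number $2$ ignores the variance profile, and the error is as large as the main term in the critical regime $q^2\asymp\log n$.

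Related work goes in three directions. First, building on \cite{BvH}, Lata{\l}a, van Handel and Youssef \cite{LvHY} proved $\E\|H\|\le2+C\eta$ for all $\kappa$; see also \cite{ASTY,BrvH2}. The theory of intrinsic freeness \cite{BBvH,BCSvH,BrvH1} gives the correct main term for any profile, but it requires $q^2$ to exceed a higher power of $\log n$. Second, the critical regime was solved for constant variances by Alt, Ducatez and Knowles \cite{ADK} and by Tikhomirov and Youssef \cite{TY}, and for bipartite graphs in \cite{DWWZ}. In these models outliers are caused by rows of large norm, as they are in the subcritical regime \cite{BBK2}. We know of no such result for a general profile. Third, one may ask for the norm up to a constant. This is known for identically distributed entries \cite{Seg} and for Gaussian entries \cite{LvHY}. For weighted random signs the answer was conjectured in \cite{LS}. Lata{\l}a \cite{Lat} proved it for weights in $\{0,1\}$, and in general up to a factor $\log\log\log n$; see \cite{Mel} for other distributions.

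We treat these three questions together. Our main term is Lehner's formula \cite{Leh} for the norm of a free model, evaluated at the realized values $|H_{ij}|^2$ rather than at the variances. It therefore detects both the edge of the bulk and the outliers. The upper bound has two steps.
\begin{enumerate}
\item Given deterministic weights $g_i>0$, we construct a diagonal majorant of $H$ with entries close to $1/g_i+\sum_j|H_{ij}|^2g_j$. For constant weights this is the type of majorant that \cite{BBK} obtains from the Ihara--Bass formula. We do not use the nonbacktracking matrix and we count no walks.
\item The optimal weights depend on $H$. We estimate them from a small random sample of the entries, and apply the first step to the remaining entries.
\end{enumerate}
Following a resolvent as increments are added is an idea from the barrier method \cite{BSS} and from the method of random characteristics \cite{vSW}. Viewing a change of measure as a drift is familiar from stochastic proofs of functional inequalities \cite{Lehec}.

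Our contributions are as follows.
\begin{enumerate}
\item A two-sided estimate of the extreme eigenvalues, valid for all Hermitian matrices with independent centred entries (Theorem \ref{thm:main}).
\item An optimal error term for bounded entries (Theorem \ref{thm:bounded}), and a proof of the conjecture of \cite{LS} (Corollary \ref{cor:LS}).
\item A version of \eqref{BBK} for all $q$ and $\kappa$ (Corollary \ref{cor:sparse}).
\item The location of the largest outlier for an arbitrary profile, under a condition on $\kappa$ that cannot be relaxed (Theorems \ref{thm:outlier} and \ref{thm:ER}).
\end{enumerate}

\section{Main results}

Throughout, $n\ge2$, $k=2\vee\log n$, and $C,c$ denote positive universal constants. Inequalities between vectors, as well as $1/g$ and $\sqrt S$, are understood entrywise. We write $\preceq$ for the order on Hermitian matrices and $\row X=\max_i(\sum_j|X_{ij}|^2)^{1/2}$. The matrix $H\in M_n(\mathbb C)$ is always Hermitian, with independent centred entries $(H_{ij})_{i\le j}$, and we set
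\[
S_{ij}=\E|H_{ij}|^2\,,\qquad T_{ij}=|H_{ij}|^2\,.
\]

\begin{definition}
For a Hermitian matrix $X$ let
\[
\Lambda(X)=\inf_{g\in(0,\infty)^n}\ \max_i\Bigl(\frac1{g_i}+\sum_j|X_{ij}|^2g_j\Bigr)\,.
\]
\end{definition}

This is the norm of the matrix of free variables with variances $|X_{ij}|^2$ \cite{Leh,BBvH}, although we shall not use that fact. It lies between $\row X$ and $2\row X$. Our errors are expressed through
\[
\sigma=\E\row H\,,\qquad R=\sup_{\|x\|=\|y\|=1}\bigl(\E|\ip x{Hy}|^k\bigr)^{1/k}\,.
\]

\begin{theorem}\label{thm:main}
For every $H$ with $R<\infty$,
\[
\E\bigl|\lm(H)-\Lambda(H)\bigr|\le C\bigl(R+\sqrt{\sigma R}\bigr)\,.
\]
\end{theorem}

Thus $\lm(H)=(1+o(1))\Lambda(H)$ on the scale $\sigma$ whenever $R=o(\sigma)$. For bounded entries the square root is not needed if $R$ is computed with random signs of the maximal size.

\begin{theorem}\label{thm:bounded}
Suppose that $|H_{ij}|\le a_{ij}$ for a deterministic symmetric matrix $(a_{ij})$, and set
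\[
\cR=\sup\Bigl\{\|(a_{ij}b_{ij})\|\,:\ b_{ij}=b_{ji}\in[0,1],\ \sum_{i\le j}b_{ij}^2\le k\Bigr\}\le\sqrt{2k}\,\max_{i,j}a_{ij}\,.
\]
Then
\[
\E\bigl|\lm(H)-\Lambda(\sqrt S)\bigr|\le C\cR\,.
\]
\end{theorem}

Applying these theorems to $H$ and to $-H$ shows that both also hold with $\|H\|$ in place of $\lm(H)$. In the next statement $\Log x=1\vee\log x$.

\begin{corollary}\label{cor:LS}
Let $X=(a_{ij}\varepsilon_{ij})_{i,j\le m}$, with $a_{ij}\in\mathbb R$ and independent uniform signs $\varepsilon_{ij}$. Let $\sigma_1$ and $\sigma_2$ be the largest Euclidean norms of a row and of a column of $(a_{ij})$. Then
\begin{equation}\label{LS1}
\E\|X\|\le\sigma_1+\sigma_2+C\sup_{\|x\|,\|y\|\le1}\|\ip x{Xy}\|_{L^{\Log m}}\,.
\end{equation}
Moreover, as conjectured in \cite{LS}, up to universal constants
\begin{equation}\label{LS2}
\E\|X\|\asymp\sigma_1+\sigma_2+\max_{1\le l\le m}\ \min_{|I|\le l}\ \sup_{\|x\|,\|y\|\le1}\Bigl\|\sum_{i,j\notin I}a_{ij}\varepsilon_{ij}x_iy_j\Bigr\|_{L^{\Log l}}\,.
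\end{equation}
\end{corollary}

We now turn to the class of matrices studied in \cite{BBK}.

\begin{assumption}\label{ass}
For some $q,\kappa>0$ we have $\sum_jS_{ij}\le1$, $S_{ij}\le\kappa/n$ and $|H_{ij}|\le1/q$ for all $i,j$.
\end{assumption}

Under this assumption we set
\[
\eta=\frac{\sqrt k}q\,,\qquad p=\frac{\kappa q^2}n\,,\qquad
\bar\sigma=\frac{\eta}{\sqrt{\log(1+\eta^2)}}\,,\qquad
\bar R=\frac{\eta}{\sqrt{\log(1+1/p)}}\,.
\]
For a random graph, $p$ is the largest edge probability. Note that $\bar\sigma\ge1$.

\begin{corollary}\label{cor:sparse}
Under Assumption \ref{ass}, for all $q$ and $\kappa$,
\begin{equation}\label{sparse1}
\E\bigl|\|H\|-\Lambda(\sqrt S)\bigr|\le C\eta\,,\qquad
\E\bigl|\|H\|-\Lambda(H)\bigr|\le C\bigl(\bar R+\sqrt{\bar\sigma\bar R}\bigr)\,,
\end{equation}
and
\begin{equation}\label{sparse2}
\E\|H\|\le2+\frac{C\eta}{\sqrt{1\vee\log(\eta\wedge p^{-1})}}\,.
\end{equation}
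In particular, \eqref{BBK} holds for every $q$ as soon as $\kappa\le n/k$.
\end{corollary}

The next result says that the largest outlier is always caused by a single row. For $\lambda>\Lambda(\sqrt S)$, the set of $g>0$ satisfying $1/g+Sg\le\lambda$ is nonempty, closed, bounded below by $1/\lambda$, and stable under entrywise minima. It therefore has a least element $m(\lambda)$, which is the solution of the vector Dyson equation. Define
\begin{equation}\label{Lstar}
\Lambda_*(H)=\inf_{g>0}\max_i\Bigl[\Bigl(\frac1{g_i}+(Sg)_i\Bigr)\vee(Tg)_i\Bigr]
=\inf\bigl\{\lambda>\Lambda(\sqrt S):Tm(\lambda)\le\lambda\bigr\}\,.
\end{equation}
Set $\psi(\alpha)=2$ for $\alpha\le2$ and $\psi(\alpha)=\alpha/\sqrt{\alpha-1}$ for $\alpha\ge2$.

\begin{theorem}\label{thm:outlier}
Suppose that Assumption \ref{ass} holds with $q\ge1$, and that $\bar R/\bar\sigma\to0$ as $n\to\infty$. Then, in probability,
\[
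\|H\|=\Lambda_*(H)+o(\bar\sigma)\le\psi\bigl(\row H^2\bigr)+o(\bar\sigma)\,.
\]
The inequality is an equality if $\min_i\sum_jS_{ij}\to1$.
\end{theorem}

For $q^2\asymp\log n$ the hypothesis reads $\kappa=o(n/\log n)$, and the error is $o(1)$.

\begin{remark}[Sharpness]
Let $H$ be block diagonal, with blocks of size $q^2/p\le n^{1/4}$ whose off-diagonal entries are $\pm1/q$ with probability $p/2$ each and zero otherwise. Let $l=\lfloor(\log n/\log(2/p))^{1/2}\rfloor$ and suppose that $2\le l\le q^2/p$. The first $l$ vertices of a block span a clique of positive entries with probability at least $n^{-1/2}$. Hence $\|H\|\ge(l-1)/q\ge c\bar R$ with high probability, so the dependence on $p$ in Corollary \ref{cor:sparse} is needed. For $p=1$ and $q^2=l$ we get $\|H\|\ge c\eta\to\infty$, whereas $\Lambda(H)=\Lambda(\sqrt S)\le2$ and $R,\cR\le C\eta$. The terms $R$ and $\cR$ in Theorems \ref{thm:main} and \ref{thm:bounded} are therefore attained.

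For $p=1$ and $q^2\sim b\log n$, with $b$ fixed but arbitrarily large, randomly signed cliques satisfy $\liminf\|H\|>2=\Lambda_*(H)$ by \cite[Theorem 1.3]{ASTY}. So the hypothesis $\bar R/\bar\sigma\to0$ of Theorem \ref{thm:outlier} cannot be replaced by a small fixed bound on $\bar R/\bar\sigma$.
\end{remark}

\begin{remark}
We expect that the term $\sqrt{\sigma R}$ can be removed from Theorem \ref{thm:main} for all $H$, but we have not proved this. Theorem \ref{thm:bounded} removes it for weighted random signs, where $S=T$ and $\cR\le CR$ by \eqref{Hit} below.
\end{remark}

\subsection{Overview of proofs}

Suppose that $H\preceq D$ with $D$ diagonal, and let $u$ be the top eigenvector of $H$. Then $\E\lm(H)\le\sum_l\E[|u_l|^2D_{ll}]$. It is therefore enough to bound the mean of $D_{ll}$ under the measure tilted by $|u_l|^2$, and after a harmless regularization this tilt is polynomially bounded. Under such a tilt, the conditional mean of the unrevealed entries has norm $O(R)$. A small uniform increase of $D$ compensates this drift and makes the Green function a supermartingale.

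Section \ref{sec:prelim} collects elementary facts. In Section \ref{sec:main} we reveal one entry at a time and prove Theorem \ref{thm:main}. In Section \ref{sec:bounded} we reveal one vertex at a time, which makes the total drift finite, and prove Theorem \ref{thm:bounded} and Corollary \ref{cor:LS}. Section \ref{sec:sparse} contains the proofs of Corollary \ref{cor:sparse} and Theorem \ref{thm:outlier}.

\section{Application to inhomogeneous Erd\H{o}s--R\'enyi graphs}

Let $A$ be the adjacency matrix of the graph on $\{1,\dots,n\}$ whose edges are present independently with probabilities $p_{ij}$. Let $d=\max_i\sum_jp_{ij}$, and let $\Delta$ be the largest degree of the graph.

\begin{theorem}\label{thm:ER}
Suppose that $\liminf d/\log n>0$ and $\max_{i,j}p_{ij}\to0$. Then, in probability,
\[
\frac{\|A-\E A\|}{\sqrt d}=\frac{\Lambda(A)}{\sqrt d}+o(1)\le\psi\Bigl(\frac\Delta d\Bigr)+o(1)\,,
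\]
with equality if all expected degrees are $(1+o(1))d$. If $d\ge\log n/(\log4-1)$, then $\|A-\E A\|\le(2+o(1))\sqrt d$.
\end{theorem}

For example, the formula $\psi(\Delta/d)$ found in \cite{ADK,TY} for the complete graph holds for percolation on every regular graph, provided that the retention probability tends to zero and $d\ge c\log n$.

\begin{proof}
The matrix $H=(A-\E A)/\sqrt d$ satisfies Assumption \ref{ass} with $q=\sqrt d$ and $p=\max p_{ij}$. Hence $\bar\sigma=O(1)$ and $\bar R\to0$. Since $\row{\E A}\le\sqrt{pd}$, Lemma \ref{lem:Lambda} below gives $\Lambda(H)=\Lambda(A)/\sqrt d+o(1)$, and also $\row H=\sqrt{\Delta/d}+o(1)$. The first two claims now follow from \eqref{sparse1} and Theorem \ref{thm:outlier}. For the last one, Chernoff's bound gives $\P(\Delta\ge\alpha d)\le n\e^{-d(\alpha\log\alpha-\alpha+1)}\to0$ for every $\alpha>2$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

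We shall use the Cauchy--Schwarz inequality in the form
\begin{equation}\label{CS}
\frac{|x+y|^2}{1/g+1/g'}\le g|x|^2+g'|y|^2\qquad(g,g'>0)\,.
\end{equation}

\begin{lemma}\label{lem:Lambda}
We have $\row X\le\Lambda(X)\le2\row X$ and $|\Lambda(X)-\Lambda(Y)|\le2\row{X-Y}$.
\end{lemma}

\begin{proof}
A constant $g$ gives the upper bound. If $g$ gives the value $\lambda$, then $g\ge1/\lambda$, whence $\row X^2\le\lambda^2$. Given weights $g$ for $X$ and $g'$ for $Y$, the weights $(1/g+1/g')^{-1}$ and \eqref{CS} show that $\Lambda(X+Y)\le\Lambda(X)+\Lambda(Y)$. The last claim follows.
\end{proof}

Let $X\succ0$ and $G=X^{-1}$. We write $G^{(i)}$ for the inverse of $X$ with row and column $i$ removed, padded with zeros. Let $\be_i$ be the $i$-th basis vector and $h=X_{ii}\be_i-X\be_i$. Schur's complement formula gives
\begin{gather}
1/G_{ii}=X_{ii}-\ip h{G^{(i)}h}\,,\qquad
\ip y{Gy}=\ip y{G^{(i)}y}+G_{ii}\bigl|y_i+\ip h{G^{(i)}y}\bigr|^2\,,\label{Schur1}\\
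G_{jj}-G^{(i)}_{jj}=\frac{|G_{ij}|^2}{G_{ii}}\,,\qquad
\sum_j\frac{|G_{ij}|^2}{G_{ii}}=\frac{(G^2)_{ii}}{G_{ii}}\le\|G\|\,.\label{Schur2}
\end{gather}
In particular $G^{(i)}\preceq G$ and $G_{ii}\ge1/X_{ii}$.

An \emph{edge} is a pair $e=\{i,j\}$ with $i\ne j$. We set $H_e=H_{ij}\be_i\be_j^*+H_{ji}\be_j\be_i^*$, and $H_F=\sum_{e\in F}H_e$ for a set of edges $F$. For a positive function $f=f(H)$ we write $\E_fZ=\E[fZ]/\E f$. Auxiliary random variables that are independent of $H$ remain so under $\E_f$, and keep their law.

\section{Revealing entries and proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Reduction to bounded entries}

Let $\tilde H$ be obtained from $H$ by setting to zero the diagonal and all entries of modulus larger than $\e^4R$, and then subtracting the mean. Since $\E|H_{ij}|^k\le R^k$,
\[
\E\max_i|H_{ii}|\le n^{1/k}R\le\e R\,,\qquad
\E\sum_{i\ne j}|H_{ij}-\tilde H_{ij}|^2\le n^2R^2\e^{-4(k-2)}\le\e^8R^2\,.
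\]
Thus $\E\|H-\tilde H\|\le CR$. The form $\ip x{Hy}$ is a sum of independent centred terms, so symmetrization and the contraction principle show that the parameter $R$ of $\tilde H$ is at most $4R$. By Lemma \ref{lem:Lambda} and scaling, we may therefore assume that
\begin{equation}\label{norm1}
H_{ii}=0\,,\qquad|H_{ij}|\le1\,,\qquad R\le1\,,
\end{equation}
and we have to prove that $\E|\lm(H)-\Lambda(H)|\le C(1+\sqrt\sigma)$. By Jensen's inequality, $H_F$ satisfies \eqref{norm1} for every set of edges $F$. In the rest of this section $s_0$ is a sufficiently large universal integer and $s\ge s_0$.

\subsection{A diagonal majorant}

\begin{proposition}\label{prop:edge}
Assume \eqref{norm1} and let $g\in(0,1/s]^n$ be deterministic. Let $(\tau_e)$ be independent standard exponential variables, independent of $H$. There is a diagonal matrix $D\succeq0$, a function of $H$ and $\tau$, such that $\sum_{e:\,\tau_e\le\log s}H_e\preceq D$ and
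\[
\E_fD_{ll}\le\Bigl(1+\frac Cs\Bigr)\E_f\Bigl[\frac1{g_l}+(Tg)_l\Bigr]+Cs
\]
for every $l$ and every function $f=f(H)$ with values in $[n^{-4},2]$.
\end{proposition}

The following deterministic lemma describes one step of the construction.

\begin{lemma}\label{lem:step}
Let $X\succ0$ and suppose that all diagonal entries of $G=X^{-1}$ are at most $1/s$. For $e=\{i,j\}$ set
\[
P_e=\frac{1+\rho}{1-2/s}\,|H_{ij}|^2\bigl(G_{jj}\be_i\be_i^*+G_{ii}\be_j\be_j^*\bigr)\,,\qquad\rho=\frac{|G_{ij}|}{\sqrt{G_{ii}G_{jj}}}\,.
\]
Then $X-H_e+P_e\succ0$, and its inverse $\tilde G$ satisfies
\[
\tilde G\preceq G+GH_eG\,,\qquad\tilde G^{(l)}\preceq G^{(l)}+G^{(l)}H_eG^{(l)}\quad\text{for all }l\,.
\]
\end{lemma}

\begin{proof}
The matrix $K=G^{1/2}H_eG^{1/2}$ has norm at most $G_{ii}+G_{jj}\le2/s$. Hence $0\prec(1+K)^{-1}\preceq1-K+K^2/(1-2/s)$, that is,
\[
0\prec(G+GH_eG)^{-1}\preceq X-H_e+\frac{H_eGH_e}{1-2/s}\,.
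\]
The restriction of $G$ to $\{i,j\}$ is at most $(1+\rho)\diag(G_{ii},G_{jj})$, so the last term is at most $P_e$. This proves the claims on $X-H_e+P_e$ and $\tilde G$. If $l\notin e$, the same argument applies to the minor, because $G^{(l)}\preceq G$. If $l\in e$, the minor only receives a nonnegative diagonal term, and $G^{(l)}H_eG^{(l)}=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:edge}]
Put $t_*=\log s$ and $\xi=s/\log s$. We define $X(t)\succ0$ and $G(t)=X(t)^{-1}$ for $t\in[0,t_*]$. Start from $X(0)=\diag(1/g)$, and let $\dot X=\xi I$ between the times $\tau_e$. At time $\tau_e$, replace $X$ by $X-H_e+P_e$. Then, for $i=1,\dots,n$ in turn, add $s$ to $X_{ii}$ if $G_{ii}>1/s$; we call this a \emph{correction at $i$}.

A correction at $i$ decreases $G$ and increases $1/G_{ii}$ by $s$. It therefore brings $G_{ii}$ below $1/s$, and lowers it by at least $1/(2s)$. So Lemma \ref{lem:step} applies at every step, and $X$ and $G$ are bounded by deterministic constants. Let $D$ be the diagonal part of $X(t_*)$. Then $X(t_*)=D-\sum_{\tau_e\le t_*}H_e\succ0$. Below, the terms of a sum over jumps are evaluated just before the jump.

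\emph{The drift.} For a deterministic set of edges $F$ and a unit vector $x$, H\"older's inequality gives
\[
\bigl|\E_f[\ip x{H_Fx}\mid H_{F^c}]\bigr|\le\bigl(2n^4\,\E|\ip x{H_Fx}|^k\bigr)^{1/k}\le C_0:=2\e^4\,.
\]
Let $x_t$ be a bounded left-continuous vector process that depends only on the times $\tau_e<t$ and the corresponding entries. The clocks ring at rate one. Conditioning on the clocks and using the last bound with $F=F_t=\{e:\tau_e\ge t\}$, we obtain
\begin{equation}\label{drift}
\E_f\sum_{\tau_e\le t_*}\ip{x_{\tau_e}}{H_ex_{\tau_e}}=\int_0^{t_*}\E_f\ip{x_t}{H_{F_t}x_t}\,dt\le C_0\,\E_f\int_0^{t_*}\|x_t\|^2dt\,.
\end{equation}
If the $l$-th coordinate of $x_t$ vanishes, the edges containing $l$ do not contribute. In that case $x_t$ may also depend on the entries and clocks of all these edges.

We apply \eqref{drift} three times, assuming that $\xi\ge2C_0$. Between jumps we have $\dot G=-\xi G^2$, and likewise for $G^{(l)}$.

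First, let $N_l$ be the number of corrections at $l$. By Lemma \ref{lem:step},
\[
0\le G_{ll}(t_*)\le g_l-\xi\int_0^{t_*}(G^2)_{ll}\,dt+\sum_{\tau_e\le t_*}(GH_eG)_{ll}-\frac{N_l}{2s}\,.
\]
Using \eqref{drift} with $x=G\be_l$, we get
\begin{equation}\label{est1}
\E_fN_l\le2sg_l\le2\,.
\end{equation}
Second, $\log G_{ll}$ increases by at most $(GH_eG)_{ll}/G_{ll}$ at time $\tau_e$. It starts below $-\log s$ and ends above $-\log D_{ll}$. Taking $x=G\be_l/\sqrt{G_{ll}}$, we get
\begin{equation}\label{est2}
\E_f\int_0^{t_*}\frac{(G^2)_{ll}}{G_{ll}}\,dt\le\frac2\xi\,\E_f\log\frac{D_{ll}}s\,.
\end{equation}
Third, for $j\ne l$ we follow $|H_{lj}|^2G^{(l)}_{jj}$ up to time $\tau_{\{l,j\}}\wedge t_*$. Taking $x_t=|H_{lj}|\ind_{t\le\tau_{\{l,j\}}}G^{(l)}(t-)\be_j$, we get
\begin{equation}\label{est3}
\E_f\bigl[|H_{lj}|^2\,G^{(l)}_{jj}(\tau_{\{l,j\}}-)\,\ind_{\tau_{\{l,j\}}\le t_*}\bigr]\le g_j\,\E_f|H_{lj}|^2\,.
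\end{equation}

\emph{The diagonal.} By construction,
\[
D_{ll}=\frac1{g_l}+s+sN_l+\sum_{j:\,\tau_{\{l,j\}}\le t_*}\frac{|H_{lj}|^2(1+\rho)G_{jj}}{1-2/s}\,.
\]
By \eqref{Schur2} we have $\rho^2G_{jj}=|G_{lj}|^2/G_{ll}=G_{jj}-G^{(l)}_{jj}$. Since $\rho\le1/s+s\rho^2/4$, this gives
\[
(1+\rho)G_{jj}\le\Bigl(1+\frac1s\Bigr)G^{(l)}_{jj}+s\,\frac{|G_{lj}|^2}{G_{ll}}\,.
\]
The first term is controlled by \eqref{est3}. As the clocks have rate one, the mean of the sum over $j$ of $|G_{lj}|^2/G_{ll}$ is at most the left-hand side of \eqref{est2}. Together with \eqref{est1} and $|H_{lj}|\le1$, we find
\[
\E_fD_{ll}\le\frac1{g_l}+3s+\Bigl(1+\frac Cs\Bigr)\E_f(Tg)_l+C\log s\ \E_f\log\frac{D_{ll}}s\,.
\]
The claim follows from $\log(D_{ll}/s)\le D_{ll}/s^2+\log s$.
\end{proof}

\subsection{Estimating the weights from a sample}

Let $(\delta_e)$ be independent Bernoulli variables of mean $1/s$, and set $\hat T_{ij}=s\,\delta_{\{i,j\}}T_{ij}$ and $\hat T_{ii}=0$. We write $\E_\delta$ for the expectation over $\delta$.

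\begin{lemma}\label{lem:sample}
There is a vector $\hat g$, depending only on $s$ and $\hat T$, with entries in $[1/(s^2+3s),1/s]$ and the following property. For every realization of $H$ with $\Lambda(H)<s^2$,
\[
\E_\delta\bigl[1/\hat g+T\hat g\bigr]\le s^2+Cs\,.
\]
\end{lemma}

\begin{proof}
Define $g^0=0$ and
\[
1/g^{t+1}=s+(s^2+2s-\hat Tg^t)_+\,.
\]
Let $N=\lceil\sqrt s\rceil$ and $\hat g=\sum_{t=1}^Nw_tg^t$, where $w_t=\frac2{N+1}\sin^2\frac{\pi t}{N+1}$. These weights sum to one, and $\sum_{t=2}^N\sqrt{w_tw_{t-1}}=\cos\frac\pi{N+1}$.

Fix $H$ with $\Lambda(H)<s^2$. Choose $v>0$ with $1/v+Tv\le s^2$, and define $v'$ by $1/v'=1/v+s$. The row sums of $T$ are at most $s^4$ by Lemma \ref{lem:Lambda}. Using $\e^y-1\le y/(1-y)$ for $y=sT_{ij}v_j'\le sv_j'<1$, we get
\[
\E_\delta\,\e^{(\hat Tv')_i}\le\exp\sum_j\frac{T_{ij}v_j'}{1-sv_j'}=\e^{(Tv)_i}\,.
\]
Thus $(\hat Tv')_i>(Tv)_i+s$ has probability at most $\e^{-s}$.

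Let $B_i^t$ be the event $(\hat Tg^t)_i>(Tv)_i+2s$, and let $\omega_t$ be the largest probability of $B_i^t$ over $i$. Outside $B_i^t$ we have $g_i^{t+1}\le v_i'$, and we always have $g_i^{t+1}\le1/s$. Since $\hat T_{ij}\le sT_{ij}$,
\[
(\hat Tg^{t+1})_i\le(\hat Tv')_i+\sum_jT_{ij}\ind_{B_j^t}\,.
\]
Markov's inequality gives $\omega_{t+1}\le\e^{-s}+s^3\omega_t$. As $\omega_0=0$, we obtain $\omega_t\le s^{3t}\e^{-s}\le s^{-4}$ for $t\le N$.

The quantity $1/g_i^{t+1}+(\hat Tg^t)_i$ equals $s^2+3s$ outside $B_i^t$, and is never larger than $s^2+3s+s^4$. Averaging over $t$ yields
\[
\E_\delta\Bigl[\sum_{t=1}^N\frac{w_t}{g^{t+1}}+\hat T\hat g\Bigr]\le s^2+3s+1\,.
\]
By Cauchy--Schwarz,
\[
\hat g_i\sum_{t=1}^N\frac{w_t}{g_i^{t+1}}\ge\Bigl(\sum_{t=2}^N\sqrt{w_tw_{t-1}}\Bigr)^2\ge1-\frac{\pi^2}s\,.
\]
Finally, $\hat g$ is nondecreasing in $\delta$, so that $\E_\delta[\hat T_{ij}\hat g_j]=T_{ij}\E_\delta[\hat g_j\mid\delta_{\{i,j\}}=1]\ge T_{ij}\E_\delta\hat g_j$. The last three estimates prove the lemma.
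\end{proof}

\subsection{The upper bound}

Let $s(H)$ be the least integer $s\ge s_0$ with $s^2>\Lambda(H)$. Since $\Lambda(H)\le2\sqrt n$, it takes at most $Cn$ values, all satisfying $s^2\le Cn$. Fix such a value $s$ and let $\Omega_s=\{s(H)=s\}$. Let $u=u(H)$ be a unit top eigenvector of $H$ on $\Omega_s$, and zero elsewhere. Set $f_l=|u_l|^2+n^{-4}$.

Take $H$, $\delta$ and $\tau$ independent. Condition on $\delta$ and on the entries $H_e$ with $\delta_e=1$. This fixes $\hat g$, while the matrix of the remaining entries satisfies \eqref{norm1}. Apply Proposition \ref{prop:edge} to that matrix with $g=\hat g$. Each edge satisfies $\delta_e=0$ and $\tau_e\le\log s$ with probability $(1-1/s)^2$, independently of $H$. Therefore
\begin{align*}
\Bigl(1-\frac1s\Bigr)^2\E\ip u{Hu}\le\sum_l\E[f_lD_{ll}]
&\le\sum_l\E\Bigl[f_l\Bigl(\Bigl(1+\frac Cs\Bigr)\Bigl(\frac1{\hat g_l}+(T\hat g)_l\Bigr)+Cs\Bigr)\Bigr]\\
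&\le(s^2+Cs)\,\P(\Omega_s)+Cn^{-2}\,.
\end{align*}
In the last step we used Lemma \ref{lem:sample} for the part $|u_l|^2$ of $f_l$, and the bound $1/\hat g+T\hat g\le Cn$ for the part $n^{-4}$. We sum over $s$ and use $s(H)\le s_0+1+\sqrt{\Lambda(H)}$ together with $(s(H)-1)^2\le s_0^2+\Lambda(H)$. The result is
\begin{equation}\label{upper}
\E\lm(H)\le\E\Lambda(H)+C(1+\sqrt\sigma)\,.
\end{equation}

\subsection{The lower bound}

For an integer $1\le z\le4n$ and an index $i$, let $G^{(i)}$ be the padded inverse of the $i$-th minor of $z-H$, and let $h=H\be_i$. For a set $J$ of indices let $h_J$ be the restriction of $h$ to $J$, and set
\[
\gamma_{i,z,J}=\frac{|\ip{h_{J^c}}{G^{(i)}h_J}|}{\|G^{(i)}h_J\|}\,,
\]
with the value $0$ if this is undefined. The vector $h_{J^c}$ is independent of $G^{(i)}h_J$, and $R\le1$. Hence $\E\gamma_{i,z,J}^k\le1$. Let $\gamma$ be the maximum over $i$ and $z$ of the average of $\gamma_{i,z,J}$ over all $J$. Then $\E\gamma^k\le4n^2$, so that $\E\gamma^2\le C$.

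Now choose $t=1+\row H^{1/2}$ and $z=\lceil\lm(H)+t\rceil\le4n$. The matrix $G=(z-H)^{-1}$ is positive, and $\|G^{(i)}\|\le\|G\|\le1/t$. The sum $Z_i=\sum_{j\ne j'}\bar h_jG^{(i)}_{jj'}h_{j'}$ is four times the average over $J$ of $\ip{h_{J^c}}{G^{(i)}h_J}$. Thus $|Z_i|\le4\gamma\row H/t$. With $g_i=G_{ii}$, the identities \eqref{Schur1} and \eqref{Schur2} give
\[
\frac1{g_i}+(Tg)_i=z-Z_i+\sum_jT_{ij}\frac{|G_{ij}|^2}{G_{ii}}\le z+4\gamma\row H^{1/2}+1\,.
\]
By Cauchy--Schwarz, $\E(\Lambda(H)-\lm(H))_+\le C(1+\sqrt\sigma)$. Together with \eqref{upper}, this proves Theorem \ref{thm:main}.\qed

\section{Revealing vertices and proof of Theorem \ref{thm:bounded}}\label{sec:bounded}

By scaling we assume that $\cR=1$, so that $a_{ij}\le1$. Removing the diagonal changes $\lm(H)$ and $\Lambda(\sqrt S)$ by at most $2$, so we also assume that $H_{ii}=0$.

\subsection{Transport}

We use Marton's inequality \cite{Mar}; see also \cite[Chapter 8]{BLM}. If $\mu$ is a product measure and $\nu\ll\mu$, there is a coupling of $Y\sim\nu$ and $Y'\sim\mu$ such that
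\[
\E\sum_e\P(Y_e\ne Y_e'\mid Y)^2\le2\int\log\frac{d\nu}{d\mu}\,d\nu\,.
\]

\begin{lemma}\label{lem:transport}
Let $F$ be a set of edges, and let $Y$ be a random matrix whose law has density at most $2n^2$ with respect to that of $H_F$. There is a universal constant $C_1$ such that $\|\E Y\|\le C_1$ and $\E\lm(Y)\le\E\lm(H_F)+C_1$. Moreover, for every set of indices $U$ and all deterministic $x\in\mathbb C^n$, $g\in(0,\infty)^n$ and $\phi>0$,
\begin{equation}\label{transport}
\E\sum_{i\in U}\frac{|(Yx)_i|^2}{1/g_i+\phi}\le\sum_{i\in U}\sum_jg_iS_{ij}|x_j|^2+\frac{C_1^2}\phi\|x\|^2\,.
\end{equation}
\end{lemma}

\begin{proof}
Take Marton's coupling, with $Y'$ distributed as $H_F$. Set $V=Y-\E[Y'\mid Y]$ and $b_{ij}=\P(Y_{ij}\ne Y_{ij}'\mid Y)$. Then $|V_{ij}|\le2a_{ij}b_{ij}$, and the definition of $\cR$ gives
\[
\|V\|^2\le4\Bigl(1\vee\frac1k\sum_{i<j}b_{ij}^2\Bigr)\,.
\]
Hence $\E\|V\|^2\le C_1^2$. All three claims follow from the decomposition $Y=\E[Y'\mid Y]+V$ and Jensen's inequality, using \eqref{CS} for the last one.
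\end{proof}

\subsection{A diagonal majorant}

\begin{proposition}\label{prop:vertex}
Let $v\in(0,\infty)^n$ be deterministic. There is a random diagonal matrix $D\succeq0$ such that $H\preceq D$ and
\[
\E_fD_{ll}\le1/v_l+(Sv)_l+C
\]
for every $l$ and every function $f=f(H)$ with values in $[n^{-2},2]$.
\end{proposition}

\begin{proof}
Let $(\tau_i)$ be independent standard exponential variables, independent of $H$. Write $I_t=\{i:\tau_i\le t\}$, and let $U_t$ be its complement. Set
\[
\phi(t)=\e^{t/2}\,,\qquad\xi(t)=\frac{3C_1^2}{\phi(t)}\,,\qquad\frac1{g_i}=\frac1{v_i}+1\,,\qquad\frac1{g_i(t)}=\frac1{g_i}+\phi(t)\,.
\]
We construct a matrix $X(t)\succ0$ indexed by $I_t$, and write $G(t)$ for its inverse, padded with zeros. Between arrivals only the diagonal changes, according to
\[
\dot X_{jj}=\sum_{i\in U_t}S_{ji}g_i+\xi(t)\,.
\]
At time $\tau_i$ we add the row and column $i$. Their off-diagonal entries are those of $-H$, and
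\[
X_{ii}=1/g_i(\tau_i)+W_i\,,\qquad W_i=\ip{H\be_i}{G(\tau_i-)H\be_i}\,.
\]
By \eqref{Schur1}, $X$ stays positive and the new value of $G_{ii}$ is $g_i(\tau_i)\le1$. Since there are only $n$ arrivals, \eqref{Schur1} also shows that $G$ is bounded by a deterministic constant. In the limit $t\to\infty$ we obtain $D-H\succ0$, where
\[
D_{ll}=\frac1{g_l}+\phi(\tau_l)+W_l+\int_{\tau_l}^\infty\Bigl(\sum_{i\in U_t}S_{li}g_i+\xi(t)\Bigr)dt\,.
\]
We have $\E\phi(\tau_l)=2$, $\int_0^\infty\xi=6C_1^2$, and $\E(\tau_i-\tau_l)_+=1/2$ for $i\ne l$. Therefore
\begin{equation}\label{Dll}
\E_fD_{ll}\le1/v_l+\tfrac12(Sv)_l+\E_fW_l+C\,.
\end{equation}

To estimate $W_l$, condition on $\tau_l$ and on $y=H\be_l$. For $t<\tau_l$ define
\[
Q(t)=\ip y{G(t)y}+\sum_{i\in U_t}g_i(t)|y_i|^2\,.
\]
We claim that $Q$ is a supermartingale under $\E_f$. Write $x=G(t)y$, $U=U_t\setminus\{l\}$ and $\beta^2=\sum_{i\in U}g_i(t)^2|y_i|^2$; recall that $y_l=0$. Between arrivals,
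\[
\dot Q\le-\sum_{i\in U}\sum_jg_iS_{ij}|x_j|^2-\xi\|x\|^2-\frac\phi2\beta^2\,.
\]
Each $i\in U$ arrives at rate one. By \eqref{Schur1}, its arrival increases $Q$ by
\[
g_i(t)\bigl(|y_i+(Hx)_i|^2-|y_i|^2\bigr)=2g_i(t)\operatorname{Re}\bigl(\bar y_i(Hx)_i\bigr)+g_i(t)|(Hx)_i|^2\,.
\]
Here $(Hx)_i$ involves only edges in the set $F$ of edges that avoid $l$ and are not contained in $I_t$. Given the past, the law of $H_F$ under $\E_f$ has density at most $2n^2$ with respect to its original law. By Lemma \ref{lem:transport}, the conditional mean of the sum over $i\in U$ of these increments is at most
\[
2C_1\beta\|x\|+\sum_{i\in U}\sum_jg_iS_{ij}|x_j|^2+\frac{C_1^2}\phi\|x\|^2\,.
\]
Since $2C_1\beta\|x\|\le\phi\beta^2/2+2C_1^2\|x\|^2/\phi$, the total drift is nonpositive, as claimed.

Thus $\E_fQ(\tau_l-)\le\E_fQ(0)$. The clocks are independent of $y$, so this reads
\[
\E_fW_l\le\sum_j\E_f|H_{jl}|^2\,\Bigl(g_j(0)-\int_0^\infty\e^{-2t}g_j(t)\,dt\Bigr)\,.
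\]
By Jensen's inequality the integral is at least $\frac12(1/g_j+4/3)^{-1}$. By convexity,
\[
g_j(0)=(1/g_j+1)^{-1}\le\tfrac12g_j+\tfrac12(1/g_j+2)^{-1}\,.
\]
Hence the bracket is at most $g_j/2$. Finally, \eqref{transport} with $x=\be_l$, $\phi=1$ and weights $v$ gives $\E_f\sum_j|H_{jl}|^2g_j\le(Sv)_l+C_1^2$. So $\E_fW_l\le\frac12(Sv)_l+C$, and \eqref{Dll} concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bounded}}

Write $\Lambda=\Lambda(\sqrt S)\le2\sqrt n$, and choose $v$ with $1/v+Sv\le\Lambda+1$. Let $u$ be a unit top eigenvector of $H$ on the event $\lm(H)>\Lambda$, and zero elsewhere. Proposition \ref{prop:vertex} with $f=|u_l|^2+n^{-2}$ gives
\[
\E\ip u{Hu}\le\sum_l\E\bigl[(|u_l|^2+n^{-2})D_{ll}\bigr]\le\bigl(\E\|u\|^2+1/n\bigr)(\Lambda+C)\,.
\]
Hence $\E(\lm(H)-\Lambda)_+\le C$. It remains to prove that $\Lambda\le\E\lm(H)+C$.

Let $z=\E\lm(H)+C_1+2$ and $\Omega=\{\lm(H)\le z-1\}$. Then $\P(\Omega^c)\le n^{-2}$, since otherwise the law of $H$ conditioned on $\Omega^c$ would contradict Lemma \ref{lem:transport}. On $\Omega$ let $G=(z-H)^{-1}$, and set $g_i=\E[G_{ii}\mid\Omega]$.

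Let $\Omega_i\supset\Omega$ be the event that the $i$-th minor of $H$ is at most $z-1$. It is independent of $h=H\be_i$, and on it $0\le\ip h{G^{(i)}h}\le n$. Using \eqref{Schur2} in the last step, we get
\[
\E\bigl[\ip h{G^{(i)}h}\ind_\Omega\bigr]\ge\sum_jS_{ij}\E\bigl[G^{(i)}_{jj}\ind_{\Omega_i}\bigr]-\frac1n\ge\P(\Omega)\bigl((Sg)_i-1\bigr)-\frac1n\,.
\]
By Jensen's inequality and \eqref{Schur1}, $1/g_i\le z-\E[\ip h{G^{(i)}h}\mid\Omega]\le z-(Sg)_i+2$. Thus $\Lambda\le z+2$, which completes the proof.\qed

\subsection{Proof of Corollary \ref{cor:LS}}

We may assume that $X\ne0$. Apply Theorem \ref{thm:bounded} to $H=\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$, so that $n=2m$ and $\lm(H)=\|X\|$. The weights $1/\sigma_2$ on the rows and $1/\sigma_1$ on the columns give $\Lambda(\sqrt S)\le\sigma_1+\sigma_2$. Hitczenko's estimate \cite{Hit} states that, for $r\ge1$ and real coefficients $c_e$,
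\begin{equation}\label{Hit}
\Bigl\|\sum_ec_e\varepsilon_e\Bigr\|_{L^r}\asymp\sup\Bigl\{\sum_ec_eb_e:\ |b_e|\le1,\ \sum_eb_e^2\le r\Bigr\}\,.
\end{equation}
We apply it to $c_{ij}=a_{ij}x_iy_j$. Since $k\le2\Log m$, it shows that $\cR$ is at most a constant times the supremum in \eqref{LS1}. This proves \eqref{LS1}.

The lower bound in \eqref{LS2} is \cite[Theorem 1.1]{LS}. The upper bound is known to hold once \eqref{LS1} holds, up to a constant factor, for all submatrices of $X$. This reduction is the proof of \cite[Remark 4.5]{LS}, and it is stated in this form in \cite[Section 1]{Lat}.\qed

\section{Sparse matrices: proofs of Corollary \ref{cor:sparse} and Theorem \ref{thm:outlier}}\label{sec:sparse}

\subsection{Proof of Corollary \ref{cor:sparse}}

For $y=q^2T_{ij}\in[0,1]$ we have $\e^{\beta y}-1\le y(\e^\beta-1)$. Taking $\beta=\log(1+1/p)$ and $\beta=\log(1+\eta^2)$ gives, respectively,
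\begin{equation}\label{orlicz}
\E\,\e^{kT_{ij}/\bar R^2}\le2\,,\qquad\sum_j\E\bigl(\e^{kT_{ij}/\bar\sigma^2}-1\bigr)\le k\,.
\end{equation}
By the first bound, the entries are subgaussian with constant $C\bar R/\sqrt k$. The same then holds for $\ip x{Hy}$ with unit vectors $x,y$, so that $R\le C\bar R$. By the second bound, $\E\exp(k\row H^2/\bar\sigma^2)\le n\e^k$, so that $\sigma^2\le2\bar\sigma^2$. With $a_{ij}=1/q$ we also have $\cR\le\sqrt2\,\eta$. Theorems \ref{thm:main} and \ref{thm:bounded} now give \eqref{sparse1}.

If $\eta\wedge p^{-1}\le\e$, then \eqref{sparse2} follows from the first estimate in \eqref{sparse1} and $\Lambda(\sqrt S)\le2$. Otherwise it follows from the second, which gives $\E\|H\|\le C(\bar\sigma+\bar R)$. Finally, $\kappa\le n/k$ means that $p^{-1}\ge\eta^2$.\qed

\subsection{Proof of Theorem \ref{thm:outlier}}

We have $\psi(\alpha)=\inf_{g>0}[(1/g+g)\vee\alpha g]$. Constant weights in \eqref{Lstar} therefore give $\Lambda_*(H)\le\psi(\row H^2)$. If all row sums of $S$ are at least $1-\epsilon$, then considering the smallest entry of $g$ gives $\Lambda_*(H)\ge(1-\epsilon)\psi(\row H^2)$. By \eqref{sparse1} and $\sigma\le C\bar\sigma$, it remains to prove that $\Lambda(H)-\Lambda_*(H)=o(\bar\sigma)$ in probability.

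From now on we replace $H$ by $H/\bar\sigma$. By \eqref{orlicz} and $q\ge1$,
\begin{equation}\label{norm2}
\sum_jS_{ij}\le1\,,\qquad\sum_j\E(\e^{kT_{ij}}-1)\le k\,,\qquad T_{ij}\le\theta:=\frac{\log(1+k)}k\to0\,.
\end{equation}
The next lemma shows that every row gives little weight to the atypical rows.

\begin{lemma}\label{lem:rare}
Fix $\epsilon\in(0,1)$. For a deterministic $v\in[0,1/\epsilon]^n$ let $\mathcal Q(v)=\{j:|((T-S)v)_j|>\epsilon\}$. For $n$ large enough depending on $\epsilon$,
\[
\max_j\P(j\in\mathcal Q(v))\le\omega:=2\e^{-\epsilon^4k/16}\,,\qquad
\P\Bigl(\max_i\sum_{j\in\mathcal Q(v)}T_{ij}>\epsilon^2\Bigr)\le2n^{-4}\,.
\]
\end{lemma}

\begin{proof}
For $|\beta|\le1$ and $y\ge0$ we have $\e^{\beta y}-1-\beta y\le\beta^2(\e^y-1)$. By \eqref{norm2}, this gives $\E\exp(\beta k\epsilon((T-S)v)_j)\le\e^{\beta^2k}$. Taking $\beta=\pm\epsilon^2/4$, we find that $|((T-S)v)_j|>\epsilon/2$ has probability at most $\omega$. The same holds if one term is omitted from the sum.

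Fix $i$. For $j\ne i$ let $\chi_j$ be the indicator of this event with the $i$-th term omitted. Once $\theta\le\epsilon^2/2$, we have $\ind_{j\in\mathcal Q(v)}\le\chi_j$. The $\chi_j$ are independent of row $i$, and each entry of $H$ enters at most two of them. For nonnegative functions $\Phi_j$ with the latter property, Finner's inequality \cite{Fin} states that $\E\prod_j\Phi_j\le\prod_j(\E\Phi_j^2)^{1/2}$. Applying it conditionally on row $i$, with $\beta=10k/\epsilon^2$, we get
\[
\E\exp\Bigl(\beta\sum_{j\ne i}T_{ij}\chi_j\Bigr)\le\prod_{j\ne i}\E\bigl(1+\omega(\e^{2\beta T_{ij}}-1)\bigr)^{1/2}\le\exp\bigl(\omega\beta\e^{2\beta\theta}\bigr)\le2
\]
for large $n$. Thus $\sum_{j\ne i}T_{ij}\chi_j>\epsilon^2/2$ has probability at most $2n^{-5}$. We conclude using $T_{ii}\le\epsilon^2/2$ and a union bound over $i$.
\end{proof}

Both $\Lambda(H)$ and $\Lambda_*(H)$ are at most $2(1\vee\row H)$, so they are tight. It therefore suffices to prove that, for fixed $\lambda>0$ and $\epsilon\in(0,1)$, the following hold with probability $1-o(1)$:
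\[
\text{(a)}\ \ \Lambda_*(H)<\lambda\ \Rightarrow\ \Lambda(H)\le\lambda+3\epsilon\,,\qquad
\text{(b)}\ \ \Lambda(H)<\lambda\ \Rightarrow\ \Lambda_*(H)\le\lambda+4\epsilon\,.
\]

For (a) we may assume that $\lambda>\Lambda(\sqrt S)$. Let $m=m(\lambda)$ and define $v$ by $1/v=1/m+\epsilon$. If $\Lambda_*(H)<\lambda$, then $Tv\le Tm\le\lambda$. Put $g=v$ outside $\mathcal Q(v)$ and $g=1/\epsilon$ on $\mathcal Q(v)$. By Lemma \ref{lem:rare}, $Tg\le Tv+\epsilon$ with probability $1-o(1)$. Then $1/g_i+(Tg)_i$ is at most $\lambda+2\epsilon$ for $i\in\mathcal Q(v)$, and at most $1/m_i+(Sm)_i+3\epsilon\le\lambda+3\epsilon$ for the other $i$. This proves (a).

For (b), define deterministic vectors by $m^0=0$ and
\[
1/m^{t+1}=(\lambda+2\epsilon-Sm^t)\vee\epsilon\,.
\]
They increase with $t$ and are bounded by $1/\epsilon$. Hence $m^{N+1}\le m^N+\epsilon$ for some $N\le n/\epsilon^2$. Let $j_0$ maximize $(Sm^N)_j$. By Lemma \ref{lem:rare}, with probability $1-o(1)$ we have $j_0\notin\mathcal Q(m^N)$ and $\sum_{j\in\mathcal Q(m^t)}T_{ij}\le\epsilon^2$ for all $i$ and all $t\le N$.

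On this event, suppose that $1/g+Tg\le\lambda$ for some $g>0$. We show by induction that $Tm^t\le Tg+\epsilon$ for $t\le N+1$. This is clear for $t=0$. If it holds for some $t\le N$, then every $j\notin\mathcal Q(m^t)$ satisfies
\begin{equation}\label{induct}
(Sm^t)_j\le(Tg)_j+2\epsilon\le\lambda+2\epsilon-1/g_j\,,
\end{equation}
so that $m_j^{t+1}\le g_j$. The indices $j\in\mathcal Q(m^t)$ contribute at most $\epsilon$ to $Tm^{t+1}$, which completes the induction. In particular, $Tm^{N+1}\le\lambda+\epsilon$. Moreover, \eqref{induct} with $t=N$ and $j=j_0$ gives $Sm^N\le\lambda+2\epsilon$. Hence $1/m^{N+1}+Sm^N\le\lambda+3\epsilon$, and so $1/m^{N+1}+Sm^{N+1}\le\lambda+4\epsilon$. Using the weights $m^{N+1}$ in \eqref{Lstar} proves (b), and with it Theorem \ref{thm:outlier}.\qed

\end{document}
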